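\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\cc}{{\bf C}}
\newcommand{\pp}{{\bf P}}
\newcommand{\qq}{{\bf Q}}
\newcommand{\rr}{{\bf R}}
\newcommand{\zz}{{\bf Z}}
\newcommand{\oo}{{\cal O}}
\newcommand{\cs}{{\cal S}}
\newcommand{\cv}{{\cal V}}
\newcommand{\mult}{{\rm mult}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\codim}{{\rm codim}}
\newcommand{\Sym}{{\rm Sym}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\setcounter{section}{-1}
\title{Seshadri constants and varieties\\ of Picard number one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

When is the local positivity of an ample divisor at a very general point as
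large, up to a constant, as its volume allows? On surfaces the only obstruction
is a fibration. We study the question in arbitrary dimension for varieties of
Picard number one, which have no fibrations. All varieties are complex.

\begin{definition}
Let $X$ be a normal projective variety, $L$ an ample $\qq$--Cartier divisor,
and $x \in X$ a smooth point. Put
$$
\epsilon(x,L) = \inf_{C \ni x} \frac{L \cdot C}{\mult_x(C)}, \qquad
m(x,L) = \sup_{D}\, \mult_x(D),
$$
where $C$ is an integral curve and $D \sim_{\qq} L$ is an effective
$\qq$--divisor. We write $\eta$ for a very general point and
$m(L) = m(\eta,L)$.
\end{definition}

\noindent
In dimension $n$ one always has
$$
\epsilon(\eta,L) \leq \sqrt[n]{L^n} \leq m(L).
$$
If $X$ maps onto a variety $Y$ with $0 < \dim Y < n$, then adding to $L$ a large
multiple of an ample divisor from $Y$ drives the outer terms apart. Nakamaye
\cite{N} proved the converse for smooth surfaces: if there is no morphism onto
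a curve, then $m(L) \leq 2\epsilon(\eta,L)$ for every $L$. For the ample
generator on a surface of Picard number one, Steffens \cite{S} had shown that
$\epsilon(\eta,L) \geq \lfloor \sqrt{L^2} \rfloor$.

In higher dimension, Hwang and Keum \cite{HK} showed that a Seshadri constant
which is small compared with the volume produces a {\em rational} map with
small fibres. Every variety has rational fibrations, however, and the
difficulty is to control their base loci. For Fano manifolds of Picard number
one the volume is bounded \cite{Nad,C,KMM,RC}, so the question does not arise.
For arbitrary manifolds of general type and Picard number one, the lower bounds
for $\epsilon(\eta,L)$ that we know of in the literature are of order $1/n$
\cite{EKL,Ba} and do not grow with $L^n$. We prove a bound with the optimal
order of growth $\sqrt[n]{L^n}$.

To state it, suppose $X$ is $\qq$--factorial of Picard number one. Weil divisors
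modulo numerical equivalence then form an infinite cyclic group. Let $L$ be its
ample generator, and define the {\em index} $\kappa \in \zz$ and the number
$\kappa'$ by
$$
K_X \equiv \kappa L, \qquad \kappa' = \max\left\{0, \frac{\kappa+1}{2}\right\}.
$$

\begin{theorem}
\label{main}
Let $X$ be a $\qq$--factorial projective variety of dimension $n \geq 2$ and
Picard number one, with klt singularities. Then
$$
\sqrt[n]{L^n} \;\leq\; m(L) \;\leq\;
(n+1)^{n^2}\big(1 + \kappa' \epsilon(\eta,L)\big).
$$
If $X$ is smooth and simply connected, and $H^0(X,\Omega^a_X) = 0$ for
$0 < a < n$, then
$$
\sqrt[n]{L^n} \;\leq\; (n+1)\big(1 + \kappa' \epsilon(\eta,L)\big).
$$
\end{theorem}

\noindent
For instance, if $K_X$ is the ample generator, the second inequality reads
$$
\epsilon(\eta,K_X) \geq \frac{\sqrt[n]{K_X^n}}{n+1} - 1.
$$
Theorem \ref{main} is false for log canonical singularities (Example
\ref{cone}). On smooth varieties it takes the form of Nakamaye's inequality.

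\begin{corollary}
\label{cor}
Let $X$ be smooth and projective, of dimension $n \geq 2$ and Picard number one,
and put $C = (n+1)^{n^2}(n+\kappa')$. Then
$$
m(L) \leq C\,\epsilon(\eta,L).
$$
Every subvariety $V \ni \eta$ of dimension $d$ satisfies
$L^d \cdot V \geq C^{-d}(L^n)^{d/n}\,\mult_\eta(V)$. If $L^n > (2nC)^n$, then
$|K_X + L|$ defines a birational map.
\end{corollary}

\noindent
For smooth threefolds the index can be removed.

\begin{theorem}
\label{three}
Every ample line bundle $A$ on a smooth projective threefold of Picard number
one satisfies
$$
\sqrt[3]{A^3} < 7\,\epsilon(\eta,A) \qquad \mbox{and} \qquad
m(A) \leq 19\,\epsilon(\eta,A).
$$
\end{theorem}

\noindent
These results fall short of a full extension of Nakamaye's theorem. We prove no
criterion for a fibration in higher Picard number, and for $n \geq 4$ we do not
know whether the constant must depend on $\kappa$.

Both theorems come from a Pl\"ucker formula which holds on every variety. For
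$t \geq 0$ let $B_t(x)$ be the intersection of the supports of all effective
$D \sim_{\qq} L$ with $\mult_x(D) > t$, and put $B_t = B_t(\eta)$. The
successive minima of Ambro and Ito \cite{AI} are
$$
e_a = \min\{t \geq 0 \,|\, \codim_\eta(B_t) < a\}, \qquad 1 \leq a \leq n.
$$
They satisfy $m(L) = e_1 \geq \dots \geq e_n = \epsilon(\eta,L)$. We write
$\Omega^{[a]}_X$ for the reflexive hull of $\Omega^a_X$. The conormal sheaf of a
dominant rational map $f: X \dashrightarrow Y$ is the saturated subsheaf of
$\Omega_X^{[1]}$ which agrees generically with $f^\ast \Omega^1_Y$.

\begin{theorem}
\label{wr}
Let $L$ be an ample $\qq$--Cartier divisor on a normal projective variety $X$ of
dimension $n \geq 2$, and let $\delta > 0$. There are rational numbers
$w_1 \geq \dots \geq w_n > 0$ and, for each $a < n$ with $w_a > w_{a+1}$, a
saturated subsheaf $\cs_a \subset \Omega_X^{[1]}$ of rank $a$, with the
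following properties.
\begin{itemize}
\item[(i)] The class
$$
L + w_n K_X + \sum_{a<n} (w_a - w_{a+1})\, c_1(\cs_a)
$$
is $\qq$--linearly equivalent to an effective Weil $\qq$--divisor.
\item[(ii)] $2w_a \leq e_a \leq (n+1)^n w_a$ for all $a$, and
$L^n \leq (n+1)^n w_1 \cdots w_n + \delta$.
\item[(iii)] If $w_a > e_{a+1}$, then $\cs_a$ is the conormal sheaf of a
dominant rational map to a variety of dimension $a$. For
$e_{a+1} \leq t < w_a$, the set $B_t$ has codimension $a$ at $\eta$, and its only
component of that codimension through $\eta$ is the closure of the leaf of this
fibration through $\eta$.
\end{itemize}
\end{theorem}

The divisor in (i) is the zero divisor of a Wronskian. In several variables the
Wronskian of a linear series is a tensor, and we turn it into a section of a
line bundle by means of its instability flag. This use of instability goes back
to Bogomolov \cite{Bo}, Kempf \cite{Kem}, and Ramanan and Ramanathan \cite{RR}.
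The main point is that the weights of this flag are comparable with the
successive minima. When the Picard number is one, the Bogomolov--Sommese theorem
shows that no $c_1(\cs_a)$ is positive, and a base locus forces $c_1(\cs_a)$ to
be negative. So (i) limits the gaps between the weights.

The closest precedent is the work of Ran and Clemens \cite{RC}, who bound the
volume of a Fano variety by playing the slopes of sheaves of differential
operators against the integrality of first Chern classes. Their kind of bound is
the case $\kappa < 0$ of Theorem \ref{main}. Differentiation with respect to the
point comes from \cite{EL,EKL}, and its effect on leading forms is studied in
\cite{FL}. Part (iii) is a version of the theorem of Hwang and Keum. Recent work
computes Seshadri constants exactly at sufficiently many points (see the account
of OpenAI's theorem in \cite{I}), or at one point of a very general member of
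certain families \cite{R}. Here there is one point, and $X$ need not be general
in its family.

\section{Main Results}

We begin with conventions. Let $(X,L)$ be as in Theorem \ref{wr}, defined over a
countable algebraically closed field $k_0 \subset \cc$. A point is very general
if it lies on no proper closed subset defined over $k_0$. Any two such points
are conjugate under ${\rm Aut}(\cc/k_0)$, so algebraic statements proved at one
of them hold at all. The point $\eta$ embeds the function field $K = k_0(X)$ in
$\cc$.

The letter $k$ denotes a positive integer such that $kL$ is Cartier and very
ample. Put $V_k = H^0(X,kL)$. On the smooth locus of $X$ let
$\cv_j \subset V_k \otimes \oo$ be the kernel of the map to the principal parts
of order $j-1$, with $\cv_0 = V_k \otimes \oo$. These subsheaves are saturated,
and they are zero for large $j$. The fibre of $\cv_j$ at $\eta$ consists of the
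sections of order at least $j$ at $\eta$. Let $T = T_\eta X$, let
$$
R_{k,j} \subset \Sym^j T^\ast
$$
be the space of degree $j$ Taylor terms of these sections, and put
$R_k = \bigoplus_j R_{k,j}$. This is a space of polynomials on $T$, defined over
$K$, of the same dimension as $V_k$.

The next lemma is essentially contained in \cite{EKL,AI,FL}. We include its
proof.

\begin{lemma}
\label{diff}
\begin{itemize}
\item[(a)] $R_k$ is stable under differentiation along every vector of $T$.
\item[(b)] Let $F$ be an irreducible component of $B_t$ through $\eta$, and let
$u \geq 0$. If $s \in V_k$ and $\ord_\eta(s) > (t+u)k$, then $\ord_x(s) > uk$ at
every point $x \in F$ at which $X$ is smooth.
\item[(c)] $e_1 \cdots e_n \leq L^n$.
\end{itemize}
\end{lemma}

\noindent
{\bf Proof of Lemma \ref{diff}}
In local coordinates, a section of $\cv_j$ is a family of elements of $V_k$ of
the form
$$
s_x(y) = \sum_{|\beta| \geq j} c_\beta(x)(y-x)^\beta.
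$$
Its derivative with respect to $x_i$ is a section of $\cv_{j-1}$. The degree
$j-1$ term of this derivative is minus the $y_i$--derivative of the degree $j$
term of $s_x$. This proves (a).

For (b), note that $F$ is defined over a finite extension $K' \subset \cc$ of
$K$. Choose a $k_0$--variety $S$ with function field $K'$, \'etale over the
smooth locus of $X$, and spread $F$ out to a subvariety $Z \subset X \times S$.
It dominates $X$ because $\eta \in F$. By linearity we may assume that $s$ is
defined over $K$. After shrinking $S$, it extends to a section $\sigma$ of $kL$
on $X \times S$. Each derivative of $\sigma$ along $S$ of order at most $uk$
gives a section of order greater than $tk$ at $\eta$, and therefore vanishes on
$Z$. At a general point of $Z$ the projection to $X$ is smooth, so the
directions along $S$ span the normal space of $Z$. Hence $\sigma$ has
multiplicity greater than $uk$ along $Z$, and (b) follows by restriction.

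For (c), fix $0 < t_a < e_a$. Since $\codim_\eta(B_{t_a}) \geq a$, for suitable
$k$ we can choose successively $s_1, \dots, s_n \in V_k$ with
$\ord_\eta(s_a) > t_a k$ whose divisors meet properly at $\eta$. Their
intersection multiplicity there is at least $k^n t_1 \cdots t_n$. It is at most
$k^n L^n$, because $kL$ is globally generated and so the other components of the
intersection contribute non--negatively (\cite{F} \S 12.2). This proves (c).

\medskip

We also recall what we need from invariant theory. Let $E$ be a vector space of
dimension $n$. A {\em weighted flag} in $E$ consists of rational numbers
$b_1 \geq \dots \geq b_n$ and nested subspaces $E_a$ of dimension $a$, one for
each {\em jump}, that is, for $a = n$ and for each $a$ with $b_a > b_{a+1}$. A
basis $y_1, \dots, y_n$ is {\em adapted} if $y_1, \dots, y_a$ span $E_a$ for each
jump $a$. Let $P \subset GL(E)$ be the stabilizer of the flag. With
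$b_{n+1} = 0$, the formula
$$
\chi(g) = \prod_a \det(g|_{E_a})^{b_a - b_{a+1}}
$$
defines a character of $P$ with rational exponents.

Let $W$ be a polynomial representation of $GL(E)$, homogeneous of positive
degree, and let $0 \neq \rho \in W$. By \cite{Kem} Theorems 2.2 and 4.2 and
\cite{RR} Proposition 1.12, there is a weighted flag, the {\em instability flag}
of $\rho$, with the following properties.
\begin{itemize}
\item[(K1)] For every adapted basis, $b = (b_1,\dots,b_n)$ is the point nearest
the origin in the convex hull of the weights of $\rho$ for the diagonal torus.
\item[(K2)] Let $W' \ni \rho$ be the $P$--stable sum of the weight spaces whose
weights $\beta$ satisfy $\langle \beta, b\rangle \geq \langle b,b \rangle$. There
is a homogeneous polynomial $\Phi$ on $W'$, of some degree $q > 0$ with
$qb \in \zz^n$, such that $\Phi(\rho) \neq 0$ and
$\Phi \circ g = \chi(g)^q\, \Phi$ for $g \in P$.
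\item[(K3)] The flag is defined over every subfield of $\cc$ over which $E$, $W$
and $\rho$ are defined.
\end{itemize}

\medskip
\noindent
{\bf Proof of Theorem \ref{wr}}
Fix a large $k$, and put $r_j = \dim R_{k,j}$ and $r = \dim V_k$. We apply the
above to
$$
E = T^\ast, \qquad W = \bigotimes_j \Lambda^{r_j} \Sym^j E,
$$
and to a generator $\rho$ of the line $\bigotimes_j \det R_{k,j}$. Put
$w_a = b_a/(rk)$. By (K3), each $E_a$ is the fibre at $\eta$ of a saturated
subsheaf $\cs_a \subset \Omega_X^{[1]}$ defined over $k_0$.

We first prove (i). Let $U$ be a smooth open subset of $X$, with complement of
codimension at least two, on which all the $\cv_j$ and $\cs_a$ are subbundles.
Taking Taylor terms gives maps
$\cv_j/\cv_{j+1} \to \Sym^j \Omega^1_U \otimes \oo_U(kL)$. Since
$\bigotimes_j \det(\cv_j/\cv_{j+1})$ is trivial, the product of their top
exterior powers is a section
$$
{\rm Wr} \in H^0\Big(U, \, \oo_U(rkL) \otimes
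\bigotimes_j \Lambda^{r_j} \Sym^j \Omega^1_U \Big).
$$
Its value at $\eta$ is a non--zero multiple of $\rho$. The $\cs_a$ reduce the
structure group of $\Omega^1_U$ to $P$. The section ${\rm Wr}$ lies in the
subbundle associated with $W'$ at very general points, hence everywhere. By
(K2), $\Phi({\rm Wr})$ is a non--zero section of a line bundle on $U$ of class
$$
qrk\Big(L + w_n K_X + \sum_{a<n} (w_a - w_{a+1})\,c_1(\cs_a)\Big).
$$
This gives (i).

We turn to (ii). Given an adapted basis, call a set $M \subset \zz_{\geq 0}^n$ of
$r$ exponents {\em admissible} if the coefficients of the monomials $y^\alpha$,
$\alpha \in M$, are independent linear forms on $R_k$. The weights of $\rho$ are
the sums $\sum_{\alpha \in M}\alpha$ with $M$ admissible. So by (K1),
\begin{equation}
\label{bary}
(kw_1,\dots,kw_n) \mbox{ is a convex combination of the points }
\frac1r \sum_{\alpha \in M} \alpha.
\end{equation}
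In particular all $w_a \geq 0$. We claim that, for each jump $a$,
\begin{equation}
\label{tc}
\mbox{if $t < 2w_a$, then $E_a$ vanishes on the tangent cone of $B_t$ at $\eta$.}
\end{equation}
Suppose that $v$ lies in this cone and that $E_a$ does not vanish on $v$. We can
choose the adapted basis so that $y_i(v) = 1$ for some $i \leq a$ and all the
other $y_l$ vanish on $v$.

Every element of $R_k$ then has degree at most $tk$ in $y_i$. Indeed, suppose a
homogeneous element contains a monomial with $y_i$--exponent $h > tk$.
Differentiating away the other variables of this monomial gives, by Lemma
\ref{diff}(a), an element of $R_{k,h}$ which does not vanish at $v$. But this is
the leading form of a section vanishing on $B_t$, a contradiction.

Filter $R_k$ by the degree in $y_i$, and let $d_h$ be the dimension of the
graded piece of degree $h$. The operator $\partial/\partial y_i$ shows that
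$d_0 \geq d_1 \geq \cdots$, and $d_h = 0$ for $h > tk$. An admissible $M$ contains
at most $d_h + d_{h+1} + \cdots$ exponents with $\alpha_i \geq h$. Therefore
$$
\sum_{\alpha \in M} \alpha_i \leq \sum_h h\, d_h \leq \frac{rtk}{2}.
$$
By (\ref{bary}) we get $w_a \leq w_i \leq t/2$, which proves (\ref{tc}).
Applying (\ref{tc}) to the first jump at or after an arbitrary index $a$ gives
$2w_a \leq e_a$.

For the lower bounds, let $c_1,\dots,c_n > 0$ and $\ell = \sum c_a x_a$. The unit
cubes $\alpha + [0,1]^n$, $\alpha \in M$, form a subset of $\rr^n_{\geq 0}$ of
volume $r$. The mean of $\ell$ on this set is at least its mean on the simplex
$\{x \geq 0,\ \ell \leq {\rm const}\}$ of volume $r$. With (\ref{bary}) this gives
$$
\sum_a c_a\Big(kw_a + \frac12\Big) \geq
\frac{n}{n+1}\,\big(n!\, r\, c_1 \cdots c_n\big)^{1/n}.
$$
Taking $c_a = (kw_a + 1/2)^{-1}$ we find
$n!\,r \leq (n+1)^n \prod_a (kw_a + 1/2)$. The $w_a$ are bounded independently
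of $k$, so
$$
L^n \leq (n+1)^n w_1 \cdots w_n + o(1) \qquad \mbox{as } k \to \infty.
$$
Combining this with Lemma \ref{diff}(c) and with $w_l \leq e_l/2$ for
$l \neq a$, we obtain $e_a \leq 2^{1-n}(n+1)^n w_a + o(1)$. Since $n \geq 2$ and
$e_a > 0$, all of (ii) holds for large $k$. In particular $w_n > 0$.

Finally suppose $e_{a+1} \leq t < w_a$. Then $a$ is a jump by (ii), and
$2t < e_a$. Thus $B_t$ and $B_{2t}$ both have codimension $a$ at $\eta$. Let $F$
be a component of $B_t$ of this codimension through $\eta$. It is also a
component of $B_{2t}$. Since $\eta \in F$, a very general point $x \in F$ is very
general in $X$. We may assume that $x$ is smooth on $F$ and lies on no other
component of $B_{2t}$. Lemma \ref{diff}(b) with $u = t$ gives
$$
B_t(x) \subset B_{2t}(\eta).
$$
As $B_t(x)$ has codimension $a$ at $x$, it coincides with $F$ near $x$. By
(\ref{tc}), applied at $x$, the space $T_xF$ is the annihilator of $\cs_a$.

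So $F$ is an integral subvariety, of full dimension, of the distribution defined
by $\cs_a$. Spreading out $F$ gives a covering family of such subvarieties.
Hence the distribution is a foliation with algebraic general leaves. It is
regular at $\eta$, and $F$ is the closure of the leaf through $\eta$. The leaves
define the required rational map to the Chow variety. This completes the proof
of Theorem \ref{wr}.

\medskip

The base locus of a rational fibration enters through the following observation.

\begin{lemma}
\label{focal}
Let $f: X \dashrightarrow Y$ be a dominant rational map of normal projective
varieties with $\dim Y < \dim X$. Suppose there is an effective ample
$\qq$--Cartier divisor $H$ on $X$, no component of which dominates $Y$. Let
$\pi: \widetilde X \to X$ be a resolution on which $f$ becomes a morphism $g$.
Then there is a $\pi$--exceptional prime divisor $G$ dominating $Y$ such that, at
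a general point $p \in G$, some $\xi \in T_pG$ satisfies $d\pi(\xi) = 0$ and
$dg(\xi) \neq 0$.
\end{lemma}

\noindent
{\bf Proof of Lemma \ref{focal}}
Let $\widetilde F$ be a general fibre of $g$ and let $d$ be its dimension. We
have $(\pi^\ast H)^d \cdot \widetilde F > 0$, while the strict transform of $H$
misses $\widetilde F$. So $(\pi^\ast H)^{d-1} \cdot G \cdot \widetilde F > 0$ for
some exceptional prime divisor $G$. Then $G$ dominates $Y$, and
$(\pi,g): G \to X \times Y$ is generically finite, hence an immersion at a general
point $p$. Since $G$ is exceptional, $d\pi$ kills some non--zero $\xi \in T_pG$,
and this vector has the required property.

\medskip
\noindent
{\bf Proof of Theorem \ref{main}}
Take $w_a$ and $\cs_a$ as in Theorem \ref{wr}, and write
$c_1(\cs_a) \equiv -\nu_a L$ with $\nu_a \in \zz$. Put $\nu_a = 0$ when
$w_a = w_{a+1}$. Part (i) says that
\begin{equation}
\label{pl}
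\sum_{a<n} (w_a - w_{a+1})\,\nu_a \leq 1 + \kappa w_n.
\end{equation}
On a klt variety, a $\qq$--Cartier reflexive subsheaf of rank one of
$\Omega_X^{[a]}$ has Iitaka dimension at most $a$. This is the
Bogomolov--Sommese theorem in the form of \cite{GKKP} Theorem 7.2. So
$\det \cs_a$ is not ample for $a < n$, which means that $\nu_a \geq 0$. We claim
that
\begin{equation}
\label{strict}
\nu_a \geq 1 \quad \mbox{whenever} \quad w_a > e_{a+1}.
\end{equation}

Suppose on the contrary that $w_a > e_{a+1}$ and that $D = c_1(\cs_a)$ is
numerically trivial. By (iii), $\cs_a$ is the conormal sheaf of a dominant map
$X \dashrightarrow Y$ with $\dim Y = a$. A multiple of $D$ lies in the divisible
group ${\rm Pic}^0(X)$, so $D + Q$ is torsion in the class group for some
$Q \in {\rm Pic}^0(X)$. The associated cyclic cover $X' \to X$ is \'etale in
codimension one, and hence $X'$ is klt (\cite{KM} Proposition 5.20). The
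inclusion $\det \cs_a \subset \Omega^{[a]}_X$ gives a non--zero form
$$
\omega \in H^0\big(X', \Omega_{X'}^{[a]} \otimes Q\big),
$$
where we keep the letter $Q$ for its pull--backs. Any prime divisor of $X$ not
dominating $Y$ is ample, so its pull--back allows us to apply Lemma \ref{focal}
to $X' \dashrightarrow Y$. Let $\widetilde X$, $\pi$, $g$, $G$, $p$ and $\xi$ be
as in that lemma.

By \cite{Keb} Theorem 5.2, reflexive forms can be pulled back functorially along
all morphisms of klt varieties, compatibly with the usual pull--back on smooth
loci. (If $X$ is smooth we can take $X' = X$, and the usual pull--back suffices.)
Over a dense open subset of $Y$, the form $\pi^\ast\omega$ is a non--zero section
of $g^\ast \Omega^a_Y \otimes Q$. This line bundle is numerically trivial on the
fibres of $g$, so the section has no zero on a general fibre. Since $G \to Y$ is
a submersion at $p$ and $dg(\xi) \neq 0$, the contraction of $\pi^\ast\omega|_G$
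with $\xi$ is not zero.

On the other hand, by functoriality $\pi^\ast\omega|_G$ is pulled back, near $p$,
from the smooth locus of $\pi(G)$. Since $d\pi(\xi) = 0$, the contraction is
zero. This contradiction proves (\ref{strict}).

Put $c = (n+1)^n$. For each $a < n$, either $w_a \leq e_{a+1} \leq c\,w_{a+1}$ or
$\nu_a \geq 1$. In both cases
$$
w_a \leq c\,w_{a+1} + (w_a - w_{a+1})\,\nu_a.
$$
Iterating, and using (\ref{pl}) and $2w_n \leq \epsilon(\eta,L)$, we obtain
$$
m(L) \leq c\,w_1 \leq c^n\big(1 + (\kappa+1)w_n\big)
\leq c^n\big(1 + \kappa'\epsilon(\eta,L)\big).
$$
This is the first assertion.

Under the hypotheses of the second assertion, numerically trivial line bundles
are trivial. So $\nu_a = 0$ at a jump $a < n$ would give a non--zero holomorphic
$a$--form. Hence $\nu_a \geq 1$ at every such jump, and (\ref{pl}) yields
$w_1 \leq 1 + (\kappa+1)w_n \leq 1 + \kappa'\epsilon(\eta,L)$. By (ii),
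$L^n \leq (n+1)^n w_1^n + \delta$. Letting $\delta \to 0$ completes the proof of
Theorem \ref{main}.

\medskip
\noindent
{\bf Proof of Corollary \ref{cor}}
By \cite{EKL} we have $1 \leq n\,\epsilon(\eta,L)$, so the first inequality
follows from Theorem \ref{main}. It gives
$\epsilon(\eta,L) \geq \sqrt[n]{L^n}/C$. The rest follows from two standard facts
(\cite{L} Propositions 5.1.9 and 5.1.19): one has
$L^d \cdot V \geq \epsilon(\eta,L)^d\,\mult_\eta(V)$, and $|K_X+L|$ is birational
when $\epsilon(\eta,L) > 2n$.

\medskip
\noindent
{\bf Proof of Theorem \ref{three}}
We may assume that $A = L$ is the generator. Write $\epsilon = \epsilon(\eta,L)$
and $m = m(L)$. We first show that
\begin{equation}
\label{vol}
L^3 \leq 16\, m\, \epsilon^2.
\end{equation}
Apply Theorem \ref{wr}. If $w_2 \leq \epsilon$, then (ii) gives
$L^3 \leq 64 \cdot \frac m2 \cdot \epsilon \cdot \frac\epsilon2 + \delta$. If this
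happens for every $\delta$, we are done.

Otherwise $w_2 > \epsilon = e_3$ for some $\delta$, and (iii) gives a rational map
to a surface, whose general fibre we may take to be irreducible. Let $F$ be the
closure of the fibre through $\eta$. It is smooth at $\eta$. If
$\epsilon < t < w_2$, any curve $C \ni \eta$ with
$L \cdot C \leq t\,\mult_\eta(C)$ lies in $B_t$, and so equals $F$. Thus
$L \cdot F = \epsilon$.

Use the notation of Lemma \ref{focal}. Let $\widetilde F$ be the smooth fibre of
$g$ over $F$, and take $p \in G \cap \widetilde F$. Let $N^\ast$ be the kernel of
$\pi^\ast\Omega^1_X|_{\widetilde F} \to \Omega^1_{\widetilde F}$, a subbundle of
rank two. It injects into the conormal bundle of $\widetilde F$, which is
trivial, and its image at $p$ vanishes on $\xi$. Hence
$$
N^\ast \subset \oo_{\widetilde F} \oplus \oo_{\widetilde F}(-p).
$$
A non--zero section of $kL$ has some multiplicity $j \leq mk$ along $F$. Since $X$
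is smooth, its degree $j$ Taylor terms along $F$ form a non--zero section of
$\Sym^j N^\ast \otimes \pi^\ast \oo_X(kL)$ on $\widetilde F$. Therefore
$$
h^0(X,kL) \leq (mk+1) \sum_{i \geq 0} h^0\big(\widetilde F, k\pi^\ast L - ip\big)
\leq (mk+1)\binom{k\epsilon+2}{2}.
$$
So $L^3 \leq 3m\epsilon^2$ in this case, and (\ref{vol}) is proved.

Lemma \ref{diff}(c) and (\ref{vol}) give $e_2 \leq 16\epsilon$. Next we show that
$m \leq e_2 + 1$. If $e_2 < m$, then $B_{e_2}$ has a divisorial component $S$
through $\eta$. For $0 \leq u < m - e_2$, some non--zero section of some $kL$ has
order greater than $(e_2+u)k$ at $\eta$. By Lemma \ref{diff}(b) it vanishes to
order greater than $uk$ along $S$. Since $S$ is numerically a positive integer
multiple of $L$, this forces $u < 1$.

Finally $\epsilon \geq 1/3$ by \cite{EKL}. Hence
$m \leq 16\epsilon + 1 \leq 19\epsilon$, and (\ref{vol}) gives
$L^3 \leq 304\,\epsilon^3 < (7\epsilon)^3$. This proves Theorem \ref{three}.

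\medskip

We end with examples showing what cannot be changed in Theorem \ref{main}. The
first shows that the absence of fibrations is not enough: the singularities along
the base locus matter.

\begin{example}
\label{cone}
Let $X$ be the projective cone over a K3 surface of degree $2g-2$ whose Picard
group is generated by the hyperplane class. Then $X$ is log canonical, its class
group is generated by $L = \oo_X(1)$, and $\kappa = -1$. The rulings give
$\epsilon(\eta,L) = 1$, while $L^3 = 2g-2$ is unbounded.
\end{example}

\begin{example}
On the klt surface $\pp(1,1,d)$ the generator $L$ is a ruling. Here $m(L) \geq 1$
and $\epsilon(\eta,L) \leq 1/d$, so the additive term in Theorem \ref{main} is
needed.
\end{example}

\begin{example}
Let $X$ be the Jacobian of a very general hyperelliptic curve of genus
$n \geq 2$, and let $L$ be the theta divisor, so that $\kappa = 0$. Embed the curve
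by means of a Weierstrass point and multiply by $2$. The image has degree $4n$
and multiplicity $2n+2$ at the origin. Thus $\epsilon(\eta,L) < 2$, while
$L^n = n!$. So the constant in the first assertion of Theorem \ref{main} must
grow at least linearly with $n$.
\end{example}

None of these examples shows that the index is needed. It enters the proof only
through the term $w_nK_X$ in Theorem \ref{wr}, which comes from differentiating
along the fibres.

\begin{question}
Let $n \geq 4$. Is there a constant $C_n$ such that
$m(L) \leq C_n\,\epsilon(\eta,L)$ on every smooth projective $n$--fold of Picard
number one?
\end{question}

\noindent
By Corollary \ref{cor}, a sequence of counterexamples would have to consist,
from some point on, of varieties of general type whose canonical classes are
divisible by larger and larger integers.

\end{document}
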